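\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\RG}{R\Gamma}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bU}{{\bf U}}
\newcommand{\bX}{{\bf X}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\bc}{{\bf c}}
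\newcommand{\br}{{\bf r}}
\newcommand{\bs}{{\bf s}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\by}{{\bf y}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\GF}{{\bG^F}}
\newcommand{\Qlbar}{{\overline{\mathbb Q}_\ell}}
\newcommand{\Vr}{{V^{\text{reg}}}}
\newcommand{\inv}{^{-1}}
\newcommand{\sh}[1]{\langle#1\rangle}

\begin{document}
\title[Morphisms between Deligne-Lusztig complexes]
{Morphisms between the cohomology complexes of Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a vanishing theorem for the morphisms between the unipotent
cohomology complexes of two arbitrary Deligne-Lusztig varieties, in any
type and with rational, integral or modular coefficients. The degree of a
non-zero morphism is bounded by the angular distance of the two braids to
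a common uniform rotation. It follows that each unipotent character has
an increasing ``perversity function'' which controls its degrees in the
cohomology of all Deligne-Lusztig varieties. The disjointness conjectured
by Brou\'e and Michel is the case where the distance is zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Throughout the paper $\bG$ is a connected reductive group over
$\overline\bbF_p$, and $F$ is an isogeny of $\bG$ having a power
$F^\delta$ which is a split Frobenius endomorphism over
$\bbF_{q^\delta}$. We fix a prime $\ell\neq p$ and an $F$-stable Borel
subgroup $\bB=\bT\bU$, with $\bT$ an $F$-stable maximal torus. We write
$(W,S)$ for the Weyl group, $N$ for its number of reflections, and
$B^+\subset B$ for its braid monoid and braid group. The canonical lift of
$w\in W$ is $\bw$, the full twist is $\bpi=\bw_0^2$, and $l:B\to\bbZ$ is
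the morphism which sends each generator $\bs$ to $1$.

Put $\CB=\bG/\bB$. For $\bb=\bs_1\ldots\bs_n\in B^+$, the Deligne-Lusztig
variety $\bX(\bb)$ consists of the sequences $(C_0,\ldots,C_n)$ in $\CB$
such that $C_{i-1}$ and $C_i$ are in relative position $s_i$ and
$C_n=F(C_0)$. The orthogonality theorem of \cite{DL} computes the Euler
characteristic of the complex of $\GF$-morphisms between the cohomologies
of two such varieties; the result depends only on the images of the two
braids in $W$. For modular representation theory one needs to know in which
degrees this complex lives, and this depends on the braids themselves.

The question has mostly been studied for a single $F$-root $\bw$ of
$\bpi$. Brou\'e and Michel \cite{BM} conjectured that the groups
$H^i_c(\bX(\bw),\Qlbar)$ are then pairwise disjoint, as Lusztig had shown
for Coxeter elements \cite{Lu}. Digne and Michel regard this as the hardest
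of the conjectures in \cite[\S 2]{DM}, and check it for the $n$-th roots in
type $A_n$ and the fourth roots in type $D_4$. Groups of rank $2$ are
studied in \cite{DMR}. The case of $\bpi$, and all roots in split type $A$,
were settled in \cite{Du} and \cite{BDR}; the latter paper also compares
$\bX(\bpi\bb)$ with $\bX(\bb)$. Recently Eteve \cite{Et} proved the
conjecture in every type, for a suitably chosen root of each order, also
with integral and modular coefficients. A formula for the degree of each
character has been conjectured by Craven \cite{Cr}.

We treat here two arbitrary braids. We represent a braid by a motion in the
complement of the reflecting hyperplanes, and we look at the angular speeds
of the roots. The roots of $\bpi$ come from motions in which all roots turn
at one constant speed $\nu$. For any $\bb$ and any real $\nu$ we let
$\|\bb\|_\nu$ be the least total deviation of the speeds from $\nu$. Our
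main result, theorem \ref{main}, says that a non-zero morphism between the
complexes attached to $\bb$ and $\bb'$ has degree at most
$\|\bb\|_\nu+\|\bb'\|_\nu$ in absolute value, and gives a similar bound
for the weights. The bound is attained as soon as $\bb$ is slower and
$\bb'$ is faster than $\nu$. Thus disjointness is the case of equality in
a comparison principle: the codegree and the coweight of a unipotent
character increase with the speed of the braid.

As in \cite{Et}, we write the complex of morphisms as an iterated extension
of $|W|$ pieces computed with sheaves on $\CB$. We do not use the pieces
given by the Bruhat cells. We use instead an exceptional collection
attached to two points of the complexified reflection representation. It
does not change when both points are rotated (section \ref{rotations}),
and for each angle of rotation it satisfies an estimate in terms of the
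length function (section \ref{complexes}). The lengths cancel when we
average over the angle. Following a rotating vector through the chambers is
an idea found in \cite[\S 3]{DM}, \cite{Be} and \cite{HN}; the ordering of
the collection is suggested by Picard-Lefschetz theory.

We do not prove Craven's formula, and unlike \cite{Et} we consider only
unipotent blocks.

\section{Results}\label{results}

Let $V$ be the complexification of the reflection representation of $W$,
with its invariant Hermitian product $\langle\ ,\ \rangle$, linear in the
first variable. We view the roots $\alpha\in\Phi$ as real linear forms of
norm $1$. Let $\Vr$ be the complement of their kernels, and let $\phi$ be
the isometry which permutes the simple roots $\alpha_s$ as $F$ permutes
$S$.

A path $z$ in $\Vr$ whose two ends have real parts off the walls defines a
braid $[z]\in B$ (see \cite[\S 3]{DM}). It depends only on the homotopy
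class of $z$, concatenation corresponds to the product, and we have
$[wz]=[z]$ for $w\in W$ and $[\phi z]=F([z])$. If $\Re z$ meets the walls
only once, leaving the fundamental chamber transversally through the wall
of $\alpha_s$, then $[z]$ is $\bs$ or $\bs\inv$, according as the argument
of $\alpha_s(z)$ increases or decreases at that time.

\begin{definition}\label{trajectory}
A trajectory of $\bb\in B$ is a $C^1$ map $x:\bbR\to\Vr$ such that
$x(t+1)=gx(t)$ for some fixed $g\in W\phi$, and such that
$[e^{i\theta}x|_{[0,1]}]$ is $F$-conjugate to $\bb$ for one, hence every,
$\theta\in\bbR$ for which it is defined. The speed of $\alpha\in\Phi$ is
$\omega_\alpha(t)=\frac1{2\pi}\frac d{dt}\arg\alpha(x(t))$. For
$\nu\in\bbR$ we put
$$\|x\|^\pm_\nu=\sum_{\alpha\in\Phi}\int_0^1
\max\bigl(0,\pm(\omega_\alpha(t)-\nu)\bigr)\,dt,\qquad
\|x\|_\nu=\|x\|_\nu^++\|x\|_\nu^-.$$
We let $\|\bb\|_\nu$ be the infimum of $\|x\|_\nu$ over the trajectories of
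$\bb$. We write $\bb\le\nu$ (resp.\ $\bb\ge\nu$) if the infimum of
$\|x\|^+_\nu$ (resp.\ of $\|x\|^-_\nu$) is $0$.
\end{definition}

Every braid has trajectories. We call $\bb$ \emph{regular of slope} $\nu$
if it has a trajectory $t\mapsto e^{2i\pi\nu t}x_0$. The $F$-root $\bw$ of
order $d$ of $\bpi$ attached to a regular element in \cite[\S 3]{DM} is
regular of slope $1/d$, and $\bw F(\bw)\ldots F^{k-1}(\bw)$ is regular of
slope $k/d$. When $F$ acts trivially on $W$, every root of $\bpi$ is
regular, by \cite[12.4]{Be}.

Choose $F^\delta$-fixed representatives $\dot s$ of the elements of $S$.
For $\bb=\bs_1\ldots\bs_n$ with image $w$ in $W$, the variety
$$\bY(\bb)=\{(g_0\bU,\ldots,g_n\bU)\mid g_{i-1}\inv g_i\in\bU\dot s_i\bU,\
g_n\bU=F(g_0)\bU\}$$
is a $\GF$-equivariant $\bT^{wF}$-torsor over $\bX(\bb)$; the choice of the
word will not matter. For $\Lambda\in\{\Qlbar,\bbZ_\ell,\bbF_\ell\}$ we let
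$C(\bb)$ be the direct summand of $\RG_c(\bY(\bb),\Lambda)[l(\bb)]$ fixed
by the elements of $\bT^{wF}$ of order invertible in $\Lambda$. It is a
perfect complex of $\Lambda\GF$-modules (see \cite{BR}). For
$\Lambda=\Qlbar$ it is $\RG_c(\bX(\bb),\Qlbar)[l(\bb)]$.

We fix an isomorphism $\Qlbar\simeq\mathbb C$. We say that a unipotent
character $\rho$ \emph{occurs in $\bX(\bb)$ in bidegree} $(u,j)$ if
$F^\delta$ has an eigenvalue of modulus $q^{\delta(l(\bb)-j)}$ on the
$\rho$-isotypic part of $H_c^{2l(\bb)-u-j}(\bX(\bb),\Qlbar)$. We call $u+j$
the codegree and $j$ the coweight.

\begin{theorem}\label{main}
Let $\bb,\bb'\in B^+$ and $\nu\in\bbR$.
\begin{itemize}
\item[(i)] For $\Lambda=\Qlbar$, $\bbZ_\ell$ or $\bbF_\ell$ we have
$$\Hom_{D^b(\Lambda\GF)}(C(\bb),C(\bb')[i])=0\quad\text{if}\quad
|i|>\|\bb\|_\nu+\|\bb'\|_\nu.$$
\item[(ii)] Assume that $\rho$ occurs in $\bX(\bb)$ in bidegree $(u,j)$ and
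in $\bX(\bb')$ in bidegree $(u',j')$. Then for all trajectories $x$ of
$\bb$ and $x'$ of $\bb'$ we have
$$\max(u-u',\,j-j')\le\|x\|_\nu^++\|x'\|_\nu^-.$$
\end{itemize}
\end{theorem}

There is no assumption on $p$, $q$ or $\ell$. Taking $\bb=\bb'$, we see
that $C(\bb)$ has no self-extensions as soon as $\|\bb\|_\nu<1/2$ for some
$\nu$. This applies to all positive regular braids, and for roots of $\bpi$
it gives the disjointness proved in \cite{Et}.

The same proof gives a version in terms of words. We write $|\by|$ for the
word length of $\by\in B$ in the generators $\bs^{\pm1}$.

\begin{theorem}\label{words}
Let $\nu=k/d$ with $d\ge1$, let $x_0$ be an $e^{2i\pi\nu}$-eigenvector of
an element of $W\phi$ with real part in the fundamental chamber, and let
$\bw$ be the braid of the path $(e^{2i\pi\nu t}x_0)_{t\in[0,1]}$. For
$\by\in B$ put
$$\|\by\|_\bw=\frac1d\sum_{m=1}^d|(\bw F)^{-m}\by(\bw F)^m|.$$
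If $\by\bw$ and $\by'\bw$ are in $B^+$, then
$\Hom(C(\by\bw),C(\by'\bw)[i])=0$ for $|i|>\|\by\|_\bw+\|\by'\|_\bw$.
\end{theorem}

Both theorems are proved in section \ref{proofs}. We now draw three
consequences of \ref{main}, using the identity
$\|x\|_\nu^+-\|x\|_\nu^-=l(\bb)-2N\nu$ of \ref{length}.

\begin{corollary}\label{monotone}
If $\bb,\bb'\in B^+$ satisfy $\bb\le\nu\le\bb'$, then
$\Hom(C(\bb),C(\bb')[i])=0$ for $|i|>l(\bb')-l(\bb)$. For
$\Lambda=\Qlbar$ this space is not zero when $i=l(\bb')-l(\bb)$.
\end{corollary}
\begin{proof}
We have $\|\bb\|_\nu=2N\nu-l(\bb)$ and $\|\bb'\|_\nu=l(\bb')-2N\nu$. The
last assertion holds because the trivial character occurs in the top
cohomology of both varieties.
\end{proof}

In particular the complexes $C(\bw)[l(\bw)]$, for $\bw$ positive and
regular, are totally ordered by the slope for the relation
``$\Hom(C,C'[i])=0$ for all $i>0$'' used to compare tilting complexes
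\cite{AI}.

\begin{corollary}\label{perversity}
For each unipotent character $\rho$ there are continuous non-decreasing
functions $u_\rho,j_\rho:\bbR\to\bbR$ with the following property. If
$\rho$ occurs in some $\bX(\bb)$ in bidegree $(u,j)$, then for every
trajectory $x$ of $\bb$ and every $\nu$, both $u-u_\rho(\nu)$ and
$j-j_\rho(\nu)$ lie in $[-\|x\|_\nu^-,\|x\|_\nu^+]$. Hence, putting
$\pi_\rho=u_\rho+j_\rho$, the character $\rho$ occurs in
$H_c^{2l(\bb)-i}(\bX(\bb),\Qlbar)$ only if
$$\pi_\rho(\nu)-2\|x\|_\nu^-\le i\le\pi_\rho(\nu)+2\|x\|_\nu^+.$$
\end{corollary}
\begin{proof}
Let $u_\rho(\nu)$ be the infimum of $u'+\|x'\|_\nu^-$ over all occurrences
$(u',j')$ of $\rho$ in some $\bX(\bb')$ and all trajectories $x'$ of
$\bb'$. The lower bound on $u$ holds by definition. By \ref{main}(ii) the
infimum is finite and the upper bound holds. Each function
$\nu\mapsto\|x'\|^-_\nu$ is non-decreasing and $2N$-Lipschitz, hence so is
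$u_\rho$. We define $j_\rho$ in the same way.
\end{proof}

If $\rho$ occurs in $\bX(\bw)$ with $\bw$ regular of slope $\nu$, its
bidegree there is thus $(u_\rho(\nu),j_\rho(\nu))$, and $\pi_\rho(\nu)$ is
the number that Craven's conjecture predicts. So the computation of the
cohomology of $\bX(\bw)$ bounds the degrees of its constituents in all
Deligne-Lusztig varieties of $\bG$.

\begin{corollary}\label{pure}
Assume that $u_\rho(\nu)=u_\rho(\nu')$, and let $\bb\in B^+$ satisfy
$\nu\le\bb\le\nu'$. Then all occurrences of $\rho$ in $\bX(\bb)$ have
$u=u_\rho(\nu)$. The multiplicity of $\rho$ in each
$H^i_c(\bX(\bb),\Qlbar)$ is therefore determined by the Lefschetz numbers
of the maps $gF^{\delta m}$, for $g\in\GF$ and $m\ge1$.
\end{corollary}
\begin{proof}
The first assertion follows from \ref{perversity}. It shows that the
modulus of an eigenvalue of $F^\delta$ on the $\rho$-isotypic part
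determines the degree, so no eigenvalue cancels in the alternating sum.
\end{proof}

These Lefschetz numbers are expressed by characters of the Hecke algebra in
\cite[3.3.7]{DMR}. We give examples in section \ref{examples}.

\section{Paths and braids}\label{paths}

We need two properties of the numbers defined in \ref{trajectory}.

\begin{lemma}\label{length}
If $x$ is a trajectory of $\bb$, then
$\|x\|_\nu^+-\|x\|_\nu^-=l(\bb)-2N\nu$.
\end{lemma}
\begin{proof}
The function $\prod_{\alpha\in\Phi}\alpha$ is invariant under $W$ and
$\phi$, so it maps $x|_{[0,1]}$ to a loop in $\mathbb C^\times$. The winding
number of this loop is $\sum_\alpha\int_0^1\omega_\alpha$. It is also
$l(\bb)$: we may deform $x$ so that $x(0)$ is a $\phi$-fixed point of the
real fundamental chamber, and then each generator of $B$ contributes $1$.
\end{proof}

The next lemma is a form of Crofton's formula.

\begin{lemma}\label{crofton}
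Let $x$ be a trajectory and let $z(t)=e^{-2i\pi\nu t}x(t)$ for $t\in[0,1]$.
There is a measurable function $n$ on $\bbR/2\pi\bbZ$, of mean value
$\|x\|_\nu$, such that $|[e^{i\theta}z]|\le n(\theta)$ for almost all
$\theta$.
\end{lemma}
\begin{proof}
For $\alpha>0$ let $f_\alpha$ be a continuous argument of $\alpha(z)$. Let
$n(\theta)$ be the number of pairs $(\alpha,t)$ with $\alpha>0$ and
$f_\alpha(t)+\theta\equiv\pi/2\pmod\pi$; these are the intersections of
$\Re(e^{i\theta}z)$ with the walls. By the change of variables formula the
mean value of $n$ is
$\frac1\pi\sum_{\alpha>0}\int_0^1|f'_\alpha|=\|x\|_\nu$. By Sard's theorem,
for almost all $\theta$ the intersections are finitely many, transversal,
and distinct from the ends. A small deformation then makes them occur one
at a time, and each contributes one letter to $[e^{i\theta}z]$.
\end{proof}

\section{Complexes on the variety of Borel subgroups}\label{complexes}

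Until the end of section \ref{trace}, $\Lambda$ is $\bbF_\ell$ or $\Qlbar$.
In the second case we work with Weil complexes relative to $F^\delta$;
the symbols $\RG$ and $\RHom$ then denote the geometric complexes, with
their action of $F^\delta$. We put $M\sh n=M[n](n/2)$, the Tate twist being
omitted when $\Lambda=\bbF_\ell$. We say that an object is \emph{filtered
by} some others if it is an iterated extension of them.

\begin{definition}
A bounded complex $E$ of finite dimensional $\Lambda$-vector spaces has
size $\le c$ if $H^i(E)=0$ for $|i|>c$ and if, when $\Lambda=\Qlbar$, each
eigenvalue of $F^\delta$ on $H^i(E)$ has modulus $q^{\delta k}$ with
$|k|\le c/2$ and $|i-k|\le c/2$.
\end{definition}

For $c<0$ this means $E=0$. The condition is stable under extensions, and
the bounds add under tensor product. The complex
$E_+=\RG_c(\bbG_m,\Lambda)\sh1$ has $(i,k)=(0,-1/2)$ and $(1,1/2)$. Hence
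both $E_+$ and $E_-=E_+[1]\simeq\RG(\bbG_m,\Lambda)\sh1$ have size $\le1$.

Let $\cD$ be the category of bounded constructible complexes on $\CB$ whose
cohomology sheaves are geometrically constant on each Bruhat cell
$\iota_v:\bB v\bB/\bB\hookrightarrow\CB$. We put
$\Delta_v=\iota_{v!}\Lambda\sh{l(v)}$ and
$\nabla_v=\iota_{v*}\Lambda\sh{l(v)}$. For $M\in\cD$ we define its
\emph{stalk} $M(v)$ by $\iota_v^*M=\Lambda\sh{l(v)}\otimes M(v)$. Then $M$
is filtered by the $\Delta_v\otimes M(v)$, and $\RHom(M,\nabla_v)$ is dual
to $M(v)$.

We recall the following standard facts on the convolution of
$\bG$-equivariant complexes on $\CB\times\CB$ (see \cite{BBM},
\cite[\S 1]{BDR}; the proofs do not depend on $\Lambda$). Let $\CO_\bs$ be
the extension by zero of $\Lambda\sh1$ from the orbit indexed by $s$. It is
invertible, and its inverse is the $*$-extension of $\Lambda\sh1$. The
$\CO_\bs$ satisfy the braid relations, which defines $\CO_\bc$ for all
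$\bc\in B$. Verdier duality, normalized so as to fix the unit, commutes
with convolution. It thus sends $\CO_\bc$ to $\CO_{\overline\bc}$, where
$\bc\mapsto\overline\bc$ is the automorphism of $B$ which inverts the
generators. We denote by $\Delta_\bc\in\cD$ the restriction of $\CO_\bc$ to
$\{\bB\}\times\CB$. We have $\Delta_\bv=\Delta_v$ and
$\Delta_{\overline\bv}=\nabla_v$.

Let $R_\bs$ be the functor on $\cD$ with kernel $\CO_\bs$. Let $\bU_s$ be
the root subgroup of $\alpha_s$, and put
$L_\bs M=a_!(\Lambda\boxtimes M)\sh1$, where $a:\bU_s\times\CB\to\CB$ is
given by $(u,C)\mapsto u\dot sC$.

\begin{lemma}\label{functors}
The functors $L_\bs$, $R_\bs$ and $F_*$ are self-equivalences of $\cD$.
They send $\Delta_\bc$ to $\Delta_{\bs\bc}$, $\Delta_{\bc\bs}$ and
$\Delta_{F(\bc)}$ respectively.
\end{lemma}
\begin{proof}
This is clear for $R_\bs$, and for $F_*$ since $F$ is a universal
homeomorphism. On $\bB$-equivariant complexes $L_\bs$ is left convolution
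by $\CO_\bs$, which gives the formula for $L_\bs\Delta_\bc$. So $L_\bs$
preserves $\cD$, and its image generates $\cD$.

It remains to see that $L_\bs$ is fully faithful. As it commutes with the
functors $R_{\bs'}$, it is enough to look at $\RHom(\Delta_1,\nabla_v)$.
For $v=1$ this complex and $\RHom(\Delta_s,\Delta_s)$ are both spanned by
the identity. For $v\ne1$ we must show that
$\RHom(\Delta_\bs,\Delta_{\bs\overline\bv})=0$. The $\bB$-equivariant
version of this complex is zero, because $\CO_\bs$ is invertible. Since
$\bB$ is connected, a lowest non-zero cohomology group of the
non-equivariant complex would survive in the equivariant one, whence the
result.
\end{proof}

\begin{lemma}\label{stalks}
Let $v\in W$, $s\in S$ and $\varepsilon=\pm1$. The stalk of
$L_\bs^\varepsilon\Delta_v$ at $sv$ is $\Lambda$. Its stalk at $v$ is $E_+$
if $\varepsilon=1$ and $sv<v$, and is $E_-$ if $\varepsilon=-1$ and $sv>v$.
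In all other cases the stalks are zero. The same holds for
$R_\bs^\varepsilon$, with $vs$ in place of $sv$.
\end{lemma}
\begin{proof}
A computation on the projective line shows that $\Delta_{\bs^2}$ is
filtered by $\Delta_s\otimes E_+$ and $\Delta_1$, and that
$\Delta_{\bs\inv}$ is filtered by $\Delta_s$ and $\Delta_1\otimes E_-$. The
lemma follows by applying \ref{functors}.
\end{proof}

\begin{definition}
An object $M\in\cD$ has level $\le c$ if $M(v)$ has size $\le c-l(v)$ for
all $v\in W$.
\end{definition}

This condition is stable under extensions.

\begin{lemma}\label{level}
\begin{itemize}
\item[(i)] The object $\Delta_{\bc'\bv\bc}$ has level
$\le|\bc'|+l(v)+|\bc|$, for all $\bc,\bc'\in B$ and $v\in W$.
\item[(ii)] For $z\neq v$, both $\nabla_v(z)$ and $\nabla_v(z)[-1]$ have
size $\le l(v)-l(z)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \ref{stalks} the functors $L_\bs^{\pm1}$ and $R_\bs^{\pm1}$ raise the
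level by at most $1$, which gives (i). We obtain $\nabla_v$ from $\Delta_1$
by applying $l(v)$ functors $L_\bs\inv$. At each step a term of the
filtration either moves to an adjacent cell, or stays and is multiplied by
$E_-$. Hence $\nabla_v(z)$ is filtered by complexes $E_-^{\otimes m}$ with
$1\le m\le l(v)-l(z)$. As
$E_-^{\otimes m}[-1]=E_+\otimes E_-^{\otimes(m-1)}$, we get (ii).
\end{proof}

For any subset $A\subset W$, let $\cD_A$ be the subcategory of objects whose
stalks vanish outside $A$. Let $\cD_A^\perp$ consist of the $M$ such that
$\RHom(\Delta_v,M)=0$ for all $v\in A$; it contains $\nabla_z$ for
$z\notin A$. It is important that the next proposition makes no assumption
on $A$.

\begin{proposition}\label{decomposition}
If $M\in\cD$ has level $\le c$, there is a distinguished triangle
$M_A\to M\to M^A\rightsquigarrow$ where $M_A\in\cD_A$ and
$M^A\in\cD_A^\perp$ both have level $\le c$.
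\end{proposition}
\begin{proof}
We use induction on the closure of the support of $M$. Let $v$ index a cell
which is open in this closure.

If $v\in A$, consider the triangle
$\Delta_v\otimes M(v)\to M\to M'\rightsquigarrow$. The object $M'$ has
smaller support, and has the stalks of $M$ away from $v$. So the induction
applies to it. We take $M^A=M'^A$; then $M_A$ is filtered by
$\Delta_v\otimes M(v)$ and $M'_A$.

If $v\notin A$, consider the triangle
$M'\to M\to\nabla_v\otimes M(v)\rightsquigarrow$. Again $M'$ has smaller
support. For $z\ne v$ its stalk $M'(z)$ is filtered by $M(z)$ and
$\nabla_v(z)[-1]\otimes M(v)$. By \ref{level}(ii), both $M'$ and
$\nabla_v\otimes M(v)$ have level $\le c$. We take $M_A=M'_A$; then $M^A$
is filtered by $M'^A$ and $\nabla_v\otimes M(v)$.
\end{proof}

The triangle is unique and functorial, since $\RHom(\cD_A,\cD_A^\perp)=0$.

Now let $\eta:W\to\bbR$ be an injective function, which we call a
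\emph{height}. For $h\in\eta(W)$ let $v(h)$ be the element of height $h$.
We use the indices ``$<h$'' and ``$\le h$'' for the subsets of $W$ on which
$\eta<h$ and $\eta\le h$, and we put $e_h=(\Delta_{v(h)})^{<h}$.

\begin{corollary}\label{collection}
The $e_h$ form a full exceptional collection of $\cD$. Each $M\in\cD$ is
canonically filtered by objects $e_h\otimes\mu_h(M)$, and:
\begin{itemize}
\item[(i)] $e_h$ is the only object of $\cD_{\le h}\cap\cD_{<h}^\perp$
whose stalk at $v(h)$ is $\Lambda$;
\item[(ii)] $e_h$ has level $\le l(v(h))$;
\item[(iii)] if $M$ has level $\le c$, then $\mu_h(M)$ has size
$\le c-l(v(h))$.
\end{itemize}
\end{corollary}
\begin{proof}
Put $v=v(h)$. By construction $e_h$ has the properties listed in (i), and
(ii) is a case of \ref{decomposition}. By (ii) the cell of $v$ is open in
the closure of the support of $e_h$, so
$\RHom(e_h,e_h)=\RHom(\Delta_v,e_h)=\Lambda$. We have
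$\RHom(e_{h'},e_h)=0$ for $h'<h$, and $\cD_{\le h}$ is generated by
$\cD_{<h}$ and $e_h$. So the collection is exceptional and full, and the
objects of $\cD_{\le h}\cap\cD_{<h}^\perp$ are the $e_h\otimes E$, which
proves (i). The canonical filtration of $M$ is given by the $M_{\le h}$.
Thus $\mu_h(M)=M_{\le h}(v)$, and (iii) follows from \ref{decomposition}.
\end{proof}

\section{Rotations}\label{rotations}

Let $y,y'\in\Vr$ have real parts in the fundamental chamber. We say that
the pair $(y,y')$ is \emph{generic} if the numbers $\Im\langle y',vy\rangle$
for $v\in W$ are distinct, and if the $2N$ numbers $\alpha(y)$ and
$\alpha(y')$ for $\alpha>0$ have distinct arguments modulo $\pi$. Generic
pairs are dense; we fix one.

We call $\theta\in\bbR$ \emph{critical} if $\Re(e^{i\theta}y)$ or
$\Re(e^{i\theta}y')$ lies on a wall. For $\theta$ not critical, let
$y_\theta$ and $y'_\theta$ be the $W$-conjugates of $e^{i\theta}y$ and
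$e^{i\theta}y'$ with real parts in the fundamental chamber, and consider
the height
$$\eta_\theta(v)=\Im\langle y'_\theta,vy_\theta\rangle.$$
Its set of values $H$ does not depend on $\theta$. For $h\in H$ we denote
by $v_\theta(h)$, $e_h^\theta$ and $\mu_h^\theta$ the data attached to
$\eta_\theta$ in section \ref{complexes}. They are $2\pi$-periodic in
$\theta$.

Let $\br_\theta$ and $\br'_\theta$ be the braids of the paths
$(e^{it\theta}y)_{t\in[0,1]}$ and $(e^{it\theta}y')_{t\in[0,1]}$. When
$\theta$ increases through a critical value, exactly one of them changes,
by right multiplication by a generator $\bs$. We define self-equivalences
$T_\theta$ of $\cD$ as follows: $T_0$ is the identity, and at such a
critical value $T_\theta$ is replaced by $R_\bs T_\theta$ if $\br_\theta$
changes, and by $L_\bs\inv T_\theta$ if $\br'_\theta$ changes. Thus
\begin{equation}\label{transport}
T_\theta\Delta_\bc\simeq\Delta_{\br_\theta^{\prime-1}\bc\,\br_\theta}
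\quad\text{for all }\bc\in B.
\end{equation}

\begin{proposition}\label{invariance}
We have $T_\theta e_h^0\simeq e_h^\theta$ and
$\mu_h^\theta(T_\theta M)\simeq\mu^0_h(M)$, for all $h\in H$ and $M\in\cD$.
\end{proposition}
\begin{proof}
The second assertion follows from the first, and it is enough to cross one
critical value. Let $\eta$ and $\tilde\eta$ be the heights before and after
it. Let $z$ and $z'$ be the limits from the left of $y_\theta$ and
$y'_\theta$, so that $\eta(v)=\Im\langle z',vz\rangle$.

Assume first that $\Re z'$ is on the wall of $\alpha=\alpha_s$. The number
$\alpha(y'_\theta)$ has positive real part and increasing argument before
the critical value, so $\alpha(z')=ia$ with $a>0$. We have
$\tilde\eta(v)=\eta(sv)$ and
$$\tilde\eta(v)-\eta(v)=-2\Im\bigl(\alpha(z')\overline{\alpha(vz)}\bigr)
=-2a\Re\alpha(vz),$$
which is negative when $sv>v$. By \ref{stalks}, $L_\bs\inv\Delta_v$ has
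stalk $\Lambda$ at $sv$, whose new height is $\eta(v)$. It has another
non-zero stalk only when $sv>v$; this stalk is at $v$, whose new height is
then smaller than $\eta(v)$.

Assume now that $\Re z$ is on the wall of $\alpha=\alpha_s$, so that
$\alpha(z)=ia$ with $a>0$. We have $\tilde\eta(v)=\eta(vs)$ and
$$\tilde\eta(v)-\eta(v)
=-2\Im\bigl(\alpha(v\inv z')\overline{\alpha(z)}\bigr)
=2a\Re\alpha(v\inv z'),$$
which is negative when $vs<v$. By \ref{stalks}, $R_\bs\Delta_v$ has stalk
$\Lambda$ at $vs$, whose new height is $\eta(v)$. It has another non-zero
stalk only when $vs<v$; this stalk is at $v$, whose new height is again
smaller.

In both cases the equivalence is thus unitriangular for the heights. By
induction on $h$ it maps the category $\cD_{\le h}$ for $\eta$ onto the
category $\cD_{\le h}$ for $\tilde\eta$, and on this category it preserves
the stalk at the element of height $h$. We conclude by \ref{collection}(i).
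\end{proof}

\section{A trace formula}\label{trace}

Let $\cD_2$ be defined as $\cD$, for the variety $\CB\times\CB$ and the
products of two Bruhat cells. An object $K\in\cD_2$ is the kernel of a
functor $\Psi_K(M)=p_{1!}(K\otimes p_2^*M)$ on $\cD$. We write
$\operatorname{Tr}K$ for the cohomology complex of the restriction of $K$
to the diagonal.

\begin{lemma}\label{diagonal}
Let $(e_h)$ be any full exceptional collection of $\cD$, with multiplicity
functors $\mu_h$. Then $\operatorname{Tr}K$ is filtered by the complexes
$\mu_h(\Psi_Ke_h)$.
\end{lemma}
\begin{proof}
Let $(e_h^\vee)$ be the dual full exceptional collection \cite{Bo}, so that
$\RHom(e_{h'},e_h^\vee)$ is $\Lambda$ for $h=h'$ and $0$ otherwise. Let
$f_h=\bbD e_h^\vee$ be the Verdier dual of $e^\vee_h$. The $f_h$ form a
full exceptional collection, and
$$\RG(\CB,M\otimes f_h)\simeq\RHom(M,e_h^\vee)^*\simeq\mu_h(M).$$
The objects $M\boxtimes f_h$ generate $\cD_2$. By the K\"unneth formula the
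categories $\cD\boxtimes f_h$ form a semi-orthogonal decomposition of
$\cD_2$, so $K$ is filtered by objects $K_h\boxtimes f_h$. All these objects
are obtained as cones of evaluation maps, hence are Weil complexes when
$\Lambda=\Qlbar$. Applying the displayed formula to $M=e_{h'}$ we get
$K_h\simeq\Psi_Ke_h$. Applying it to $M=K_h$ we get
$\operatorname{Tr}(K_h\boxtimes f_h)\simeq\mu_h(K_h)$.
\end{proof}

The next proposition is a sheaf version of the change of variables used in
the proof of the orthogonality theorem of \cite{DL}.

\begin{proposition}\label{kernel}
Let $\bb,\bb'\in B^+$ have lengths $n$ and $n'$. There is $K\in\cD_2$ such
that $\Psi_K\Delta_\bc\simeq\Delta_{\bb'F(\bc)\bb\inv}$ for all $\bc\in B$,
and such that $\operatorname{Tr}K$ is isomorphic to
$$E(\bb,\bb')=\RHom_{\Lambda\GF}\bigl(\RG_c(\bX(\bb),\Lambda)\sh n,
\RG_c(\bY(\bb'),\Lambda)\sh{n'}\bigr).$$
\end{proposition}
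\begin{proof}
Let $\gamma:\CB\to\CB\times\CB$ be the graph of $F$. By proper base change
we have $\RG_c(\bX(\bb),\Lambda)\sh n=\RG(\CB,\gamma^*\CO_\bb)$. The graph
is transverse to the $\bG$-orbits and $\CB$ is proper, so the dual of this
complex is $\RG(\CB,\gamma^*\CO_{\overline\bb})$.

Write $\bb'=\bs_1\ldots\bs_{n'}$, let
$\bZ=\bU_{s_1}\dot s_1\times\cdots\times\bU_{s_{n'}}\dot s_{n'}\times\bU$,
and let $m:\bZ\to\bG$ be the product. The variety
$$\tilde\bY=\{(g,z)\in\bG\times\bZ\mid g\inv F(g)=m(z)\}$$
is a $\GF$-torsor over $\bZ$. The map
$(g,z)\mapsto(g\bU,gz_1\bU,\ldots,gz_1\cdots z_{n'}\bU)$ is a
$\GF$-equivariant fibration of $\tilde\bY$ over $\bY(\bb')$ with fibers
$\bU$. So $\RG_c(\bY(\bb'),\Lambda)=\RG_c(\tilde\bY,\Lambda)\sh{2N}$. This
complex is perfect, whence
$$E(\bb,\bb')\simeq\RG_c(\tilde\bY,\Lambda)\otimes^L_{\Lambda\GF}
\RG(\CB,\gamma^*\CO_{\overline\bb})\sh{2N+n'}.$$
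As $\GF$ acts freely on $\tilde\bY$, the tensor product is the cohomology
with compact support of $(\tilde\bY\times\CB)/\GF$ with coefficients in the
complex deduced from $\Lambda\boxtimes\gamma^*\CO_{\overline\bb}$. The map
$(g,z,C)\mapsto(z,g\inv C)$ identifies this quotient with $\bZ\times\CB$.
Since $\CO_{\overline\bb}$ is $\bG$-equivariant, the coefficients become
its inverse image under $(z,C)\mapsto(C,m(z)F(C))$.

Define $p,p':\bZ\times\CB\times\CB\to\CB\times\CB$ by $p(z,C,C')=(C,C')$
and $p'(z,C,C')=(C,m(z)F(C'))$, and put
$K=p_!p'^*\CO_{\overline\bb}\sh{2N+n'}$. We have just shown that
$E(\bb,\bb')\simeq\operatorname{Tr}K$. The variety $\bZ$ is the contracted
product over $\bU$ of the $\bU\dot s_i\bU$ (it is $\bU$ if $n'=0$), so $m$
is equivariant for left and right actions of $\bU$. Hence $K$ is
$\bU\times\bU$-equivariant and lies in $\cD_2$.

Finally $\Psi_K$ is obtained by applying successively $F_*$, the normalized
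average over $\bU$, the functor $L_{\bs_1}\cdots L_{\bs_{n'}}$, and the
functor with kernel $\CO_{\overline\bb}$. The average fixes each
$\Delta_\bc$. The last functor sends $\Delta_\bc$ to $\Delta_{\bc\bb\inv}$,
since it applies the letters of $\overline\bb$ from right to left. We
conclude by \ref{functors}.
\end{proof}

\section{Proof of the theorems}\label{proofs}

We first put together the results of the last three sections. We keep the
notation of section \ref{rotations}.

\begin{proposition}\label{estimate}
Let $\Lambda=\bbF_\ell$ or $\Qlbar$, let $\bb,\bb'\in B^+$, and let
$\bb_1,\bb'_1\in B$ be $F$-conjugate to $\bb,\bb'$ respectively. Let
$(y,y')$ be a generic pair. Then $E(\bb,\bb')$ is filtered by complexes
$E_h$, for $h\in H$, such that for all non-critical $\theta$ and $\tau$ the
size of $E_h$ is at most
$$l(v_\tau(h))-l(v_\theta(h))+|\br_\theta\inv\bb_1F(\br_\tau)|
+|\br_\theta^{\prime-1}\bb'_1F(\br'_\tau)|.$$
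\end{proposition}
\begin{proof}
Write $\bb_1=\ba\inv\bb F(\ba)$ and $\bb'_1=\ba^{\prime-1}\bb'F(\ba')$. By
\ref{functors} there is a self-equivalence $T$ of $\cD$ which sends each
$\Delta_\bc$ to $\Delta_{\ba^{\prime-1}\bc\ba}$. We apply \ref{diagonal} to
the kernel of \ref{kernel} and to the collection $(T\inv e_h^0)$. We get a
filtration of $E(\bb,\bb')$ by the complexes
$E_h=\mu_h^0(T\Psi_KT\inv e_h^0)$.

By \ref{invariance} we have $E_h\simeq\mu_h^\theta(\Psi e_h^\tau)$, where
$\Psi=T_\theta T\Psi_KT\inv T_\tau\inv$. By (\ref{transport}) the functor
$\Psi$ sends $\Delta_v$ to $\Delta_{\bc'F(\bv)\bc\inv}$, where
$\bc=\br_\theta\inv\bb_1F(\br_\tau)$ and
$\bc'=\br_\theta^{\prime-1}\bb'_1F(\br'_\tau)$. So, by \ref{level}(i), it
raises the level by at most $|\bc|+|\bc'|$. The bound now follows from
\ref{collection}(ii) and (iii).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $x$ and $x'$ be trajectories of $\bb$ and $\bb'$, and put
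$c=\|x\|_\nu+\|x'\|_\nu$. We claim that, for $\Lambda=\bbF_\ell$ or
$\Qlbar$, the complex $E(\bb,\bb')$ has size $\le c$.

The number $c$ is continuous for the $C^1$ topology, and does not change if
a trajectory is translated by an element of $W$. We may thus assume that
$(y,y')=(x(0),x'(0))$ is a generic pair. We apply \ref{estimate} with
$\bb_1=[x|_{[0,1]}]$, $\bb'_1=[x'|_{[0,1]}]$ and $\tau=\theta-2\pi\nu$. The
path $t\mapsto e^{i\theta}e^{-2i\pi\nu t}x(t)$ is homotopic to the path
which rotates from $e^{i\theta}y$ back to $y$, follows $x$, and then
rotates $x(1)\in W\phi y$ by the angle $\tau$. Its braid is therefore
$\br_\theta\inv\bb_1F(\br_\tau)$, and the same holds for $x'$. So if $n$
and $n'$ are the functions given by \ref{crofton} for $x$ and $x'$, then
for almost all $\theta$ the size of $E_h$ is at most
$$l(v_{\theta-2\pi\nu}(h))-l(v_\theta(h))+n(\theta)+n'(\theta).$$
The first two terms cancel on average over $\bbR/2\pi\bbZ$, so the mean
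value of this bound is $c$. Since $E_h$ does not depend on $\theta$, it has
size $\le c$. This proves the claim.

Let us deduce (i). The complex $C(\bb')$ is a direct summand of
$\RG_c(\bY(\bb'),\Lambda)[l(\bb')]$, so we are done if $\Lambda=\Qlbar$. If
$\Lambda=\bbF_\ell$, then $C(\bb)[-l(\bb)]$ is the cohomology of a
$\GF$-equivariant torsor over $\bX(\bb)$ under an $\ell$-group. The powers
of the augmentation ideal of this group show that $C(\bb)$ is filtered by
copies of $\RG_c(\bX(\bb),\bbF_\ell)[l(\bb)]$, and we conclude again by the
claim. If $\Lambda=\bbZ_\ell$, then $\RHom(C(\bb),C(\bb'))$ is a perfect
complex whose reduction modulo $\ell$ has cohomology in degrees $[-c,c]$.
It is thus isomorphic to a complex of free modules in these degrees.

Let us deduce (ii). Put $\lambda=l(\bb')-l(\bb)$. The two occurrences of
$\rho$ give an eigenvalue of $F^\delta$ of modulus $q^{\delta k}$ on
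$H^i(E(\bb,\bb'))$, where
$$k=\lambda/2+j-j'\qquad\text{and}\qquad i-k=\lambda/2+u-u'.$$
By the claim both numbers are at most $c/2$. By \ref{length} we have
$(c-\lambda)/2=\|x\|_\nu^++\|x'\|_\nu^-$, whence the result.
\end{proof}

\begin{proof}[Proof of theorem \ref{words}]
Put $\theta_m=2\pi\nu m$. The point $e^{i\theta_m}x_0$ lies in
$W\phi^mx_0$, so its real part is off the walls. If $(y,y')$ is a generic
pair close enough to $(x_0,x_0)$, the angles $\theta_0,\ldots,\theta_d$ are
thus not critical, and
$\br_{\theta_m}=\br'_{\theta_m}=(\bw F)^mF^{-m}$. It follows that
$$\br_{\theta_m}\inv\,\by\bw\,F(\br_{\theta_{m-1}})
=F^m\bigl((\bw F)^{-m}\by(\bw F)^m\bigr),$$
and similarly for $\by'$. We apply \ref{estimate} with $\bb_1=\by\bw$,
$\bb'_1=\by'\bw$ and $(\theta,\tau)=(\theta_m,\theta_{m-1})$, and we
average over $m=1,\ldots,d$. The lengths of the $v_{\theta_m}(h)$ cancel,
since $\theta_d\in2\pi\bbZ$. So $E(\by\bw,\by'\bw)$ has size
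$\le\|\by\|_\bw+\|\by'\|_\bw$, and we finish as for \ref{main}(i).
\end{proof}

\section{Examples in types $A$ and $D_4$}\label{examples}

Let $\bG=\mathrm{GL}_n$ be split, and let $\bc=\bs_1\ldots\bs_{n-1}$. The
next proposition shows that multiplying a power of $\bc$ by a few generators
moves the characters by an amount which does not depend on $n$, although
their codegrees can be of the order of $n^2$.

\begin{proposition}\label{type A}
Let $k\ge0$, and let $\rho$ occur in $\bX(\bc^k)$ in codegree $i_0$. Let
$\by$ be a product, in any order, of $a$ generators and $b$ inverses of
generators, such that $\by\bc^k\in B^+$. If $\rho$ occurs in
$\bX(\by\bc^k)$ in codegree $i$, then
$$i_0-2a-4b\le i\le i_0+4a+2b.$$
\end{proposition}
\begin{proof}
We view $B$ as the braid group of the vertices of a regular $n$-gon. For a
suitable numbering, the half twists along $n-1$ consecutive sides are the
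$\bs_i$ and the rotation by $2\pi/n$ is $\bc$. So $\bc^k$ is regular of
slope $\nu=k/n$, and $i_0=\pi_\rho(\nu)$.

We represent $\bs_i^{\pm1}$ by sliding two adjacent vertices symmetrically
along the circumscribed circle until they are exchanged, letting them pass
each other by a very small half turn. Up to an arbitrarily small error, the
chord which joins them turns monotonically by $\pm\pi$. By the inscribed
angle theorem, $n-2$ other chords turn by $\pi/n$ and $n-2$ by $-\pi/n$.
Let $z$ be the motion obtained in this way for $\by$. Then
$x(t)=e^{2i\pi\nu t}z(t)$ defines a trajectory of $\by\bc^k$. A chord
corresponds to two roots, so up to an arbitrarily small error we have
$$\|x\|_\nu^+=a+(a+b)\frac{n-2}n,\qquad
\|x\|_\nu^-=b+(a+b)\frac{n-2}n.$$
We conclude by \ref{perversity}.
\end{proof}

When $k$ divides $n$, the value of $i_0$ is known from \cite{Du} and
\cite{BDR}.

Finally let $\bG$ be split of type $D_4$, and let $\rho$ be its cuspidal
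unipotent character. A Coxeter element is regular of slope $1/6$ and has
length $4$. By \cite{Lu}, $\rho$ occurs in $H^4_c$ of its variety with an
eigenvalue of modulus $q^2$, that is, in bidegree $(2,2)$. A fourth root of
$\bpi$ is regular of slope $1/4$ and has length $6$. By \cite[\S 12]{DM},
$\rho$ occurs in $H^7_c$ of its variety with an eigenvalue of modulus
$q^3$, that is, in bidegree $(2,3)$. Hence $u_\rho(1/6)=u_\rho(1/4)=2$, and
\ref{perversity} gives the following result.

\begin{proposition}
Let $\bb\in B^+$ satisfy $1/6\le\bb\le1/4$. Then the cuspidal unipotent
character of $D_4$ can occur in $H^i_c(\bX(\bb),\Qlbar)$ only for
$i=2l(\bb)-4$ and $i=2l(\bb)-5$. The corresponding eigenvalues of $F$ have
modulus $q^{l(\bb)-2}$ and $q^{l(\bb)-3}$ respectively.
\end{proposition}

\end{document}
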